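\documentclass[a4paper,12pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\R}{\mathbb R}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\smin}{\operatorname{smin}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Smoothing effect with a superquadratic potential]
{Smoothing effect for the Schr\"odinger equation \\
with a superquadratic potential: \\
a counterexample to Yajima's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smoothing effect, Fundamental solution, Superquadratic potential.}
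\subjclass[2020]{Primary 35B65, Secondary 35Q41, 35A08}

\begin{abstract}
Yajima's conjecture asserts that the fundamental solution of the
Schr\"odinger equation is nowhere $C^1$ when the potential grows faster
than quadratically. We disprove it in every dimension $n\ge3$.
We construct real analytic potentials $V(x)\ge\langle x\rangle^{m}$, $m>2$,
whose fundamental solutions are $C^\infty$ at every point with $t\ne0$.
The exponent $m$ can be taken arbitrarily large in high dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the smoothing effect for the Schr\"odinger
equation in the presence of a strongly confining potential.

Let $V\in C^\infty(\R^n;\R)$ be bounded from below, and let $H$ be the
self-adjoint closure of
\[
\frac12\sum_{j=1}^nD_j^2+V(x)
\quad\left(D_j=-i\frac{\partial}{\partial x_j}\right)
\]
on $C_0^\infty(\R^n)$. The initial value problem
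\begin{equation}\label{eqn:ivp}
\frac{\partial u}{\partial t}+iHu=0,\qquad u(0)=u_0\in L^2(\R^n)
\end{equation}
is solved by $u(t)=e^{-itH}u_0$. The distribution kernel $E(t,x,y)$ of
$e^{-itH}$ is called the fundamental solution.

When $V$ is subquadratic, with corresponding bounds on its derivatives,
$E$ is smooth for all $t\ne0$ (Yajima \cite{Ya}), and decay of $u_0$ turns into
regularity of $u(t)$. The microlocal form of this effect goes back to
Craig-Kappeler-Strauss \cite{CKS}. It was obtained for long-range metrics and
potentials of size $O(|x|^{2-\epsilon})$ by Nakamura \cite{Na} in the
$C^\infty$ class, by Martinez-Nakamura-Sordoni \cite{MNS} in the analytic
class, and by Mizuhara \cite{Mi} in Gevrey classes.
For the role of trapped geodesics see Doi \cite{Do} and Taira \cite{Ta}.
When $V$ is at most quadratic, $E$ is smooth for small $t\neq0$
(Fujiwara \cite{Fu}), but singularities may recur, as they do for the harmonic
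oscillator and its perturbations \cite{Ze}, \cite{KRY}.

Beyond quadratic growth the smoothing effect has been expected to disappear.
A particle of speed $\lambda$ is then confined to a ball of radius $o(\lambda)$,
so it has time to come back to its starting point many times.
Yajima \cite{Ya} proved that for $n=1$, under convexity and symbol type
conditions, $E$ is nowhere $C^1$ if $V$ is superquadratic.
The following statement is known as Yajima's conjecture.

\medskip
\noindent{\bf Conjecture.}\enskip
{\it In any dimension, if $V(x)\ge C|x|^{2+\epsilon}$ at infinity for some
$C,\epsilon>0$, then $E(t,x,y)$ is nowhere $C^1$.}
\medskip

Kato-Nakahashi-Tadano \cite{KNT} obtained the non-smoothness of $E$ for a
class of spherically symmetric potentials. To our knowledge the general
case has remained open, and no superquadratic potential with a smoothing
fundamental solution was known.

We show that the conjecture is false for $n\ge3$, and that the full
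smoothing effect can survive. Put $\langle x\rangle=(1+|x|^2)^{1/2}$ and
\[
m_n=\max\left\{\frac{201}{100},\ \frac{n+11}{8}\right\}.
\]
We start from an arbitrary elliptic superquadratic symbol.

\medskip
\noindent{\bf Assumption (A)}\enskip
$W\in C^\infty(\R^n;\R)$, and for some $m\in(2,m_n]$
\[
W(x)\ge\langle x\rangle^m,\qquad
|\partial^\alpha W(x)|\le C_\alpha\langle x\rangle^{m-|\alpha|}
\quad(\alpha\in\mathbb Z_+^n,\ x\in\R^n).
\]

Our main result says that the smoothing effect holds after a suitable
nonnegative potential has been added to $W$.

\begin{theorem}\label{thm:main}
Let $n\ge3$. There exists $U\in C^\infty(\R^n)$, $U\ge0$, such that for every
$W$ satisfying \textup{(A)} the potential $V=W+U$ has the following properties.
\begin{enumerate}
\item[\textup{(1)}] For some $m'>m$ and all $\alpha$,
\begin{equation}\label{eqn:symbol}
\langle x\rangle^m\le V(x)\le C\langle x\rangle^{m'},\qquad
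|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{-|\alpha|/3}V(x).
\end{equation}
\item[\textup{(2)}] For every $j\in\mathbb N$ there exists $N>0$ such that
\begin{equation}\label{eqn:main}
\sup_{t\in I}\|\langle x\rangle^{-N}H^je^{-itH}\langle x\rangle^{-N}\|_{L^2\to L^2}
<+\infty
\end{equation}
for every compact set $I\subset\R\setminus\{0\}$.
\end{enumerate}
\end{theorem}

The theorem has two consequences. The first is the counterexample.

\begin{coroll}\label{cor:fs}
For the potentials of Theorem \textup{\ref{thm:main}},
\[
E\in C^\infty((\R\setminus\{0\})\times\R^n\times\R^n).
\]
For every $n\ge3$, one of these potentials is real analytic on $\R^n$ and
satisfies $V(x)\ge\langle x\rangle^{m_n}$.
\end{coroll}

The second is the smoothing effect for rapidly decaying data.

\begin{coroll}\label{cor:decay}
Let $V$ be as in Theorem \textup{\ref{thm:main}}. If
$\langle x\rangle^Nu_0\in L^2(\R^n)$ for all $N$, then the solution of
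\eqref{eqn:ivp} is $C^\infty$ on $(\R\setminus\{0\})\times\R^n$.
\end{coroll}

\noindent{\bf Remark.}\enskip
The operator $H$ has compact resolvent, so every solution of \eqref{eqn:ivp}
is almost periodic in $L^2$. Since $m_n\to\infty$, no fixed polynomial rate of
growth forces singularities in all dimensions. We do not claim that $m_n$ is
optimal. Our potentials are not convex, and we do not settle the conjecture
for convex potentials or for $n=2$.

\medskip

The idea is that a ball of radius $o(\lambda)$ has room for a coiled tube
much longer than $\lambda$. If the tube widens slowly, a particle of speed
$\lambda$ runs down it and does not return in bounded time.
The difficulty is that the walls have finite height. Any given tube becomes
transparent at high energy, and at the transitional energies it could trap
particles. We therefore use a sequence of tubes, each placed in the straight
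entrance of the next. The $k$th tube follows an orbit of a vector field $X_k$
which is a dilation plus a fast rotation, and its potential decreases along
$X_k$. This excludes trapping at every degree of transparency.
The entrance of the next tube is invariant under the same rotation, which
allows us to continue $X_k$ along that tube. The rotation needs an axis
and a plane, and this is why we assume $n\ge3$.

The use of expanding vector fields as multipliers is classical; see
Morawetz-Ralston-Strauss \cite{MRS}. To pass from a positive commutator to
rapid decay we adapt the minimal velocity estimates of
Hunziker-Sigal-Soffer \cite{HSS}, which rest on Mourre's method \cite{Mo}.
The construction of the potential and of the multipliers is the new part.

Section \ref{sec:pot} contains the construction of $U$, and Section
\ref{sec:vf} that of an escape vector field for each large energy.
The propagation estimates are given in Section \ref{sec:prop}.
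Theorem \ref{thm:main} is proved in Section \ref{sec:thm}, and the two
corollaries in Section \ref{sec:cor}.

\section{Construction of the potential}\label{sec:pot}

Let $g$ be the integer part of $(n-1)/2$, and set
\[
\sigma=\frac{13}{10},\qquad
\nu=\begin{cases}5/3&(g=1),\\ 2&(g\ge2),\end{cases}\qquad
\mu=\sigma+g\Bigl(1-\frac1\nu\Bigr).
\]
Thus $\mu=17/10$ if $g=1$, and $\mu=13/10+g/2$ otherwise. We shall use
\begin{equation}\label{eqn:exp}
\begin{gathered}
1<\sigma<\nu<\mu,\qquad 2\sigma<\nu+1,\qquad \sigma\nu<3,\\
(m_n-1)\nu<\mu,\qquad 2\mu-\frac1\nu<\nu\mu.
\end{gathered}
\end{equation}
We choose $\delta>0$ small depending on $n$, and then $\rho_0$ large
depending on $n$ and $\delta$. In an exponent, $O(\delta)$ denotes a number
bounded by $C(n)\delta$. The constants implicit in $\lesssim$ are independent
of the index $k$ and of the parameter $\lambda$ below. We write $B(R)$ for the
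open ball of radius $R$ centered at $0$, and identify vector fields with
derivations. We fix a smooth nondecreasing function $\chi$ such that $\chi=0$
on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
\[
\rho_{k+1}=\rho_k^\nu,\qquad \Lambda_k=\rho_k^\delta,\qquad S_k=\rho_k^\sigma
\quad(k\ge0).
\]

We shall define inductively points $p_k$ and unit vectors $e_k$. Writing
$x-p_k=ze_k+\zeta$ with $\zeta\perp e_k$, we associate to them
\[
q_k(x)=\left(\frac{z^2}{S_k^2}+\frac{|\zeta|^2}{\rho_k^2}\right)^{1/2},\qquad
Z_k=\left\{\frac12\le\frac z{S_k}\le3\Lambda_k^3,\
\frac{|\zeta|}{\rho_k}\le2n\frac z{S_k}\right\}.
\]
We begin with any $e_0$ and with $p_0=-S_0e_0$, so that $0\in Z_0$.

Let $k\ge1$. In the rest of the construction we drop the index $k$ and use the
subscript $-$ for the index $k-1$. Set
\[
d=\rho_-\Lambda^{2\mu+22},\qquad s_0=\Lambda_-^4S_-,\qquad
\omega_j=\frac Sd\Bigl(\frac\rho d\Bigr)^{j-1}\quad(1\le j\le g).
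\]
By \eqref{eqn:exp}, each of the ratios $d/s_0$, $s_0/\rho$ and
$s_0^2/(\rho\rho_-)$ is bounded by a negative power of $\rho$.
On $\R\times\mathbb C^g\times\R^{n-1-2g}$ consider the skew-symmetric map
\[
J(z,\zeta_1,\dots,\zeta_g,\zeta')=(0,i\omega_1\zeta_1,\dots,i\omega_g\zeta_g,0)
\]
and the vectors $e=(1,0,\dots,0)$, $x_*=(S,\rho,\dots,\rho,0)$. Then
\begin{equation}\label{eqn:ell}
\ell:=|(1+J)x_*|=\rho^{\mu+O(\delta)},\qquad
\rho\omega_g\le\ell\le2\rho\omega_g\le2\rho^\mu.
\end{equation}
We identify this space isometrically with $\R^n$ in such a way that
$(1+J)x_*=\ell e_-$. This defines $e=e_k$ and $J=J_k$.

Define $\theta(s)$, $Q(s)$ and a curve $\Gamma(s)$ of unit speed, for $s\in\R$, by
\[
\theta'(s)=\frac{\chi(s/s_0)}{|s|+\ell},\quad\theta(0)=0,\qquad
Q=e^{\theta J},\qquad\Gamma'=Qe_-,\quad\Gamma(0)=p_-.
\]
For $s\ge0$ the derivative of $\Gamma(s)-(1+s/\ell)Q(s)x_*$ equals
$(1-\chi(s/s_0))QJx_*/\ell$. This function is therefore constant for
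$s\ge2s_0$, and we call its value $p=p_k$. Thus
\begin{equation}\label{eqn:curve}
\Gamma(s)=p+\Bigl(1+\frac s\ell\Bigr)Q(s)x_*+h(s)\quad(s\ge0),
\end{equation}
where $|h|\le2s_0$, and $h=0$ for $s\ge2s_0$. The curve is straight for
$s\le s_0$. For $s\ge2s_0$ it is an orbit of the vector field
\[
X_k(x)=(1+J_k)(x-p_k).
\]

We introduce coordinates near $\Gamma$ by
\[
\Psi(s,y)=\Gamma(s)+Q(s)y\quad(s\in\R,\ y\perp e_-,\ |y|\le3d/\Lambda).
\]
For $s\le s_0$ we have $\Psi(s,y)=p_-+se_-+y$. In general
\begin{equation}\label{eqn:frame}
d\Psi=Q\Theta,\qquad\Theta=(e_-+Ky)\,ds+dy,\qquad K=\theta'J,
\end{equation}
and \eqref{eqn:ell} gives
\begin{equation}\label{eqn:K}
\|K^{(j)}\|\lesssim\rho^{-1}s_0^{-j}\quad(j\ge0),\qquad
|s|\,\|K'\|\lesssim\rho^{-1}.
\end{equation}
The width of the tube is the increasing function
\[
w(s)=\Lambda_-\rho_-\Bigl(\frac s{S_-}\Bigr)^2
\Bigl(1+\frac s{s_0}\Bigr)^{2\delta-2}\Bigl(1+\frac s\ell\Bigr)^3\quad(s>0).
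\]
It satisfies
\begin{equation}\label{eqn:width}
\frac{sw'}w\ge2\delta+\frac{3s}{s+\ell}\quad(s>0),\qquad
\frac{sw'}w\ge\frac32\quad(0<s\le s_0/4).
\end{equation}
For $s\le2\Lambda^3\ell$ we also have
\[
w\le\Lambda_-^9\rho_-(\rho^{\mu+1})^{2\delta}(3\Lambda^3)^3\le d/\Lambda.
\]
Hence we may define the tube $\cT=\cT_k$ by
\[
r=\frac{(|y|^2+\rho_-^2)^{1/2}}{w(s)},\qquad
\cT=\Psi(\{0<s<2\Lambda^3\ell,\ r<3\}).
\]
Since $w(S_-/\Lambda_-)<\rho_-/3$, the tube is closed at one end:
\begin{equation}\label{eqn:end}
s\ge S_-/\Lambda_-\quad\text{on }\cT.
\end{equation}

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[\textup{(1)}] The map $\Psi$ is a diffeomorphism onto its image. The derivatives
of order $j\ge1$ of $\Psi$ and $\Psi^{-1}$ are $O(\rho_-^{1-j})$, and
$|\partial_x^\alpha r|\lesssim\rho_-^{-|\alpha|}$ on $\cT$.
\item[\textup{(2)}] We have $Z_-\subset\cT\cap\{r<1,\ s\le s_0\}$ and $\cT+B(\rho/4)\subset Z$.
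\item[\textup{(3)}] We have $X_kr\le-r$ on $\cT$, and $|X_k|\lesssim\ell$ on $B(\rho/4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Delta=|s-s'|/\ell$. The $e$-component of $\Gamma'$ is $S/\ell$.
Its $j$th complex component has constant modulus at least $\rho\omega_j/\ell$,
and an argument which varies by at most $\omega_j\Delta$ between $s$ and $s'$.
Therefore $|\Gamma(s)-\Gamma(s')|$ is at least $S\Delta$, and it is at least
$\rho\omega_j\Delta/2$ whenever $\omega_j\Delta\le1$.
We use the first bound if $\Delta\ge1/\omega_1$. We use the second with
index $j$ if $1/\omega_{j+1}\le\Delta\le1/\omega_j$, and with index $g$ if
$\Delta\le1/\omega_g$. This gives
\[
|\Gamma(s)-\Gamma(s')|\ge\tfrac14\min\{|s-s'|,d\}.
\]
Consequently $\Psi(s,y)=\Psi(s',y')$ implies $|s-s'|\le d$. When $s$ ranges over
an interval of length $d$, the differential $d\Psi$ stays within $O(d/\rho)$ of a
fixed isometry, by \eqref{eqn:frame} and \eqref{eqn:K}. Hence $\Psi$ is injective.
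The bounds on derivatives follow from \eqref{eqn:K}, and from $w>\rho_-/3$ and
$s\ge\rho_-$ on $\cT$.

(2) A point of $Z_-$ has coordinates satisfying $1/2\le s/S_-\le3\Lambda_-^3$
and $|y|\le2n\rho_-s/S_-$. There $w(s)\ge\Lambda_-\rho_-(s/S_-)^2/2$, so that
$r\lesssim1/\Lambda_-$. For the second inclusion, \eqref{eqn:curve} shows that
a point of $\cT+B(\rho/4)$ lies within $\rho/2$ of a point with
$z=S(1+s/\ell)$ and $|\zeta|=\sqrt g\,\rho(1+s/\ell)$, where $0<s<2\Lambda^3\ell$.

(3) By \eqref{eqn:curve}, at the point $\Psi(s,y)$ we have
\begin{equation}\label{eqn:Xk}
\Theta(X_k)=Q^{-1}X_k=(s+\ell)e_-+(1+J)y+Q^{-1}(1+J)h.
\end{equation}
Write $X_ks=s+\ell+\alpha$ and $X_ky=y+\beta$, where $\beta\perp e_-$. Then
\[
(e_-+Ky)\alpha+\beta=(1-\chi(s/s_0))Jy+Q^{-1}(1+J)h.
\]
Hence $\alpha$ and $\beta$ vanish for $s\ge2s_0$, and
$|\alpha|+|\beta|\lesssim\omega_gs_0\lesssim\ell s_0/\rho$ otherwise. Now
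\[
X_k\log r\le1+\frac{|\beta|}{\rho_-}-\frac{w'}w(s+\ell+\alpha).
\]
For $s\ge2s_0$ the right hand side is at most $-2$ by \eqref{eqn:width}.
For $s\le2s_0$ it is at most
\[
1+\frac\ell{s_0}\left(\frac{Cs_0^2}{\rho\rho_-}-\frac\delta2\right)\le-1.
\]
Finally, (2) and induction give $0\in Z_-$. So $|X_k(0)|\lesssim\ell$ by
\eqref{eqn:Xk}, and the last claim follows from $\rho\|1+J\|\lesssim\ell$.
\end{proof}

In particular
\begin{equation}\label{eqn:nest}
B(\rho_k/4)\subset Z_k\subset\cT_{k+1}\subset Z_{k+1},\qquad
|p_k|\lesssim\Lambda_k^3S_k\quad(k\ge1).
\end{equation}

We now surround the tube by a potential. Set
\[
\lambda_k=\Lambda\ell,\qquad L=\log(\lambda_k^2\Lambda^9),\qquad
P=L-\log(1+\Lambda^2q^2)-\Lambda^{-5}q^2.
\]
Since $X_kq^2=2q^2$, we have
\begin{equation}\label{eqn:P}
X_kP\le-1\quad(q\ge1/\Lambda),\qquad P<0\quad(q\ge\Lambda^3).
\end{equation}
Take a smooth even convex function $\upsilon$ with $\upsilon(\tau)=|\tau|$ for
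$|\tau|\ge1$, and put $\smin(a,b)=(a+b-\upsilon(a-b))/2$. This function lies
between $\min(a,b)-1$ and $\min(a,b)$, and equals $\min(a,b)$ if $|a-b|\ge1$.
Its two partial derivatives are nonnegative and have sum $1$.
With $F(\tau)=\chi(\tau+1)e^\tau$ we define
\[
V_k=\begin{cases}F\bigl(\smin(L(r-1),P)\bigr)&\text{on }\cT,\\
F(P)&\text{outside }\cT.\end{cases}
\]
Note that $F=0$ on $(-\infty,0]$, that $F'\ge F$, and that
$|F^{(j)}|\lesssim1+F$.

\begin{lemma}\label{lem:Vk}
The function $V_k$ is smooth and satisfies $0\le V_k\le e^{L}$.
It vanishes on $Z_-$ and outside $\{q\le\Lambda^3\}$. Moreover
\begin{gather}
|\partial^\alpha V_k|\lesssim(L/\rho_-)^{|\alpha|}(1+V_k),\label{eqn:Vk1}\\
X_kV_k\le-V_k\quad\text{on }\{q\ge1/\Lambda\}.\label{eqn:Vk2}
\end{gather}
\end{lemma}

\begin{proof}
Near $r=3$ we have $L(r-1)\ge P+1$. Near $s=2\Lambda^3\ell$ we have
$q>\Lambda^3$, hence $P<0$. So the two formulas agree near the boundary of $\cT$.
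The statements on the support follow from Lemma \ref{lem:geom} (2) and
\eqref{eqn:P}. The bound \eqref{eqn:Vk1} follows from Lemma \ref{lem:geom} (1)
and from $|\partial^\alpha P|\lesssim(\Lambda/\rho)^{|\alpha|}$, valid for
$\alpha\ne0$ and $q\le\Lambda^3$. On $\cT\cap\supp V_k$ we have $r\ge1$, so that
$X_k(L(r-1))\le-1$ by Lemma \ref{lem:geom} (3).
Together with \eqref{eqn:P} and $F'\ge F$, this gives \eqref{eqn:Vk2}.
\end{proof}

We set
\[
U=\sum_{k\ge1}V_k,\qquad V=W+U.
\]
By \eqref{eqn:nest}, $V_j=0$ on $Z_k$ for all $j>k$, while
\begin{equation}\label{eqn:supp}
\supp V_k\subset B(C\Lambda_k^3S_k)\subset B(\rho_{k+1}/4)\subset Z_{k+1}.
\end{equation}
Hence the sum is locally finite, and at most two terms are nonzero at any point.
For $k\ge2$ we have $|x|\ge\rho_{k-1}/4$ on $\supp V_k$, and $e^{L_k}$ is bounded
by a fixed power of $\rho_{k-1}$. Since $\sigma\nu<3$, we also have
$L_k/\rho_{k-1}\lesssim\langle x\rangle^{-1/3}$ on $\supp V_k$.
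Thus \eqref{eqn:Vk1} yields \eqref{eqn:symbol}, which is part (1) of
Theorem \ref{thm:main}.

\section{Escape vector field}\label{sec:vf}

Let $\lambda$ be large and choose $k$ with $\lambda_k\le\lambda<\lambda_{k+1}$.
From now on $\rho,\Lambda,S,\ell,J$ carry the index $k$, while
$\rho',\Lambda',S',\ell',L',P'$ carry the index $k+1$. The symbols
$s,y,r,w,K,\Theta$ refer to the tube $\cT_{k+1}$. We have
$\ell\le\lambda/\Lambda$ and $\rho\le\lambda\le\rho^{\nu\mu+1}$. In particular,
$\Lambda$ is bounded below by a fixed positive power of $\lambda$.
The notation $o(\cdot)$ refers to the limit $\lambda\to\infty$.

The part of the tube which matters at energy $\lambda^2$ is cut out by
\[
\kappa=\bigl(1-\chi(2r-3)\bigr)\Bigl(1-\chi\Bigl(\frac s{\lambda\Lambda'}\Bigr)\Bigr)
\in C_0^\infty(\cT_{k+1}).
\]
We have $\kappa=1$ on $Z_k$ and $|\partial^\alpha\kappa|\lesssim\rho^{-|\alpha|}$.
On $\cT_{k+1}$ we can write
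\[
V=V^\flat+V_k+V_{k+1},\qquad V^\flat=W+\sum_{j<k}V_j.
\]

\begin{lemma}\label{lem:wall}
The following hold on $\supp\kappa$.
\begin{enumerate}
\item[\textup{(1)}] $|x|\le\lambda^{\nu/\mu+O(\delta)}$ and $V^\flat=o(\lambda^2)$.
\item[\textup{(2)}] If $r\ge2$, then $V\ge\lambda^2\Lambda'$.
\item[\textup{(3)}] Near any point where $V<\lambda^2\Lambda'$, we have $V_{k+1}=F(L'(r-1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\supp\kappa$ we have $s\le2\lambda\Lambda'\le2\Lambda'^2\ell'$.
By \eqref{eqn:curve} and \eqref{eqn:nest},
\[
|x|\lesssim\rho'+\frac{S's}{\ell'}
\lesssim\rho'+\Lambda'^2S'\Bigl(\frac\lambda{\lambda_{k+1}}\Bigr)^{\sigma/\mu}
\le\lambda^{\nu/\mu+O(\delta)}+\lambda^{\sigma/\mu+O(\delta)}.
\]
This gives the first bound in (1). The second follows from $m\nu<2\mu$ and
$e^{L_{k-1}}=o(\lambda_k^2)$.

Next, \eqref{eqn:curve} gives $q_{k+1}\lesssim\Lambda'^2$. Hence
\[
L'\ge P'\ge L'-6\log\Lambda'-C\ge\log(\lambda^2\Lambda')+2.
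\]
If $r\ge2$, then $\smin(L'(r-1),P')\ge P'-1$, which proves (2).
If $V<\lambda^2\Lambda'$, then $\smin(L'(r-1),P')<P'-2$.
Therefore $L'(r-1)<P'-1$, which proves (3).
\end{proof}

The next proposition continues $X_k$ along the tube $\cT_{k+1}$. Put
\[
\Omega=\{\kappa>1/4\}\cap\{V<\lambda^2\Lambda'\}.
\]

\begin{proposition}\label{prop:vf}
There exists $X\in C_0^\infty(\R^n;\R^n)$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] $X=X_k$ on $B(\rho/4)$, and
$|\partial^\alpha X|\lesssim\lambda^{1+O(\delta)}\rho^{-|\alpha|}$ on $\R^n$.
\item[\textup{(2)}] On $\Omega$ we have
\begin{equation}\label{eqn:vf}
(\xi\cdot\nabla)X\cdot\xi\ge\frac\delta2|\xi|^2\quad(\xi\in\R^n),\qquad
-XV\ge V-o(\lambda^2).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Set $s_1=3\Lambda^3S$ and $G_0=\Lambda^5\ell/S$, and define
\begin{gather*}
a(s)=1-(1-\delta)\chi(s/s_1),\qquad b(s)=1-\chi(s/(2s_1)),\\
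G(s)=\exp\left[\chi(s/s_1)\log\bigl(1+G_0(s_1/s)^{1-\delta}\bigr)\right].
\end{gather*}
Then
\begin{equation}\label{eqn:G}
G\ge1,\qquad(sG)'\ge\delta G,\qquad
|(s\partial_s)^jG|\lesssim(\log\rho)^jG.
\end{equation}
In the coordinates of $\cT_{k+1}$ we put
\[
Y=sG\,\partial_s+(aG\,y+b\,Jy)\cdot\partial_y,\qquad X=\chi(8\kappa)Y.
\]
Recall that $y\perp e_k$, and that $J=J_k$ maps $e_k^\perp$ into itself.
The tube is straight for $s\le\Lambda^4S$, in particular on $\supp b$.
For $s\le s_1$ we have $x=p_k+se_k+y$ and $Y=se_k+y+Jy=X_k$.
This applies on $Z_k\supset B(\rho/4)$.

On $\supp\kappa$ we have $|y|\le\rho^{1+O(\delta)}$ and, by \eqref{eqn:end},
$s\ge\rho^{\sigma-\delta}$. Moreover
\[
sG\le s+G_0s_1(s/s_1)^\delta\lesssim\lambda^{1+O(\delta)},\qquad
|Jy|\le\ell|y|/\rho\le\lambda^{1+O(\delta)}.
\]
Now (1) follows from \eqref{eqn:G} and Lemma \ref{lem:geom} (1).

We turn to (2), noting that $X=Y$ on $\Omega$. The Euclidean metric is
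$|\Theta|^2$, so the first quantity in \eqref{eqn:vf} is the value of the
quadratic form $\mathcal L_Y\Theta\cdot\Theta$ at $\xi$.
By \eqref{eqn:frame}, and since $K=0$ on $\supp b$, the Lie derivative is
\begin{align*}
\mathcal L_Y\Theta={}&(sG)'e_k\,ds+(aG+bJ)\,dy\\
&+\bigl[(aG)'y+b'Jy+\bigl((sG)'K+sGK'+aGK\bigr)y\bigr]\,ds.
\end{align*}
The ratios $|y|/s$ and $|y|/\rho'$ are bounded by negative powers of $\rho$.
By \eqref{eqn:K} and \eqref{eqn:G}, all terms in the square bracket other than
$b'Jy$ are therefore $o(G)$. On $\supp b'\subset[2s_1,4s_1]$ we have
$|y|\lesssim\Lambda^7\rho$ and $G\ge G_0/4$, so
\[
|b'Jy|\lesssim\frac{\Lambda^7\ell}{s_1}\lesssim\frac{G_0}\Lambda=o(G).
\]
Since $J$ is skew-symmetric and $|Ky|\log\rho=o(1)$, we obtain
\[
\mathcal L_Y\Theta\cdot\Theta
=(sG)'\,ds^2+aG|dy|^2+o(G)(ds^2+|dy|^2)\ge\frac\delta2|\Theta|^2.
\]

It remains to estimate $YV$. We treat the three parts of $V$ in turn.

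First, $y\cdot Jy=0$ and \eqref{eqn:width} give
\[
Y\log r\le G\Bigl(a-\frac{sw'}w\Bigr)\le-\delta.
\]
Indeed, $a\le1$ and $sw'/w\ge3/2$ for $s\le2s_1$, while $a=\delta$ and
$sw'/w\ge2\delta$ for $s\ge2s_1$. As $\delta L'\ge1$,
Lemma \ref{lem:wall} (3) shows that $YV_{k+1}\le-V_{k+1}$ on $\Omega$.

Second, a point of $\supp V_k$ has the form $p_k+ze_k+\zeta$ with
$|z|\le\Lambda^3S$ and $|\zeta|\le\Lambda^3\rho$.
By Lemma \ref{lem:geom} (1), its coordinates for the tube $\cT_{k+1}$ are
$s=z$ and $y=\zeta$. If it belongs to $\Omega$, then $Y=X_k$ there, and
$q_k\ge s/S\ge1/\Lambda$ by \eqref{eqn:end}.
Hence $YV_k\le-V_k$ by \eqref{eqn:Vk2}.

Third, Lemma \ref{lem:wall} (1) and \eqref{eqn:exp} give
\[
|XW|\lesssim\lambda^{1+(m-1)\nu/\mu+O(\delta)}=o(\lambda^2).
\]
For $j<k$ we have $\supp V_j\subset B(\rho/4)$, where $|X|\lesssim\ell$.
By \eqref{eqn:Vk1},
\[
\sum_{j<k}|XV_j|\lesssim\ell\,\rho_{k-1}^{2\mu-1/\nu+O(\delta)}=o(\ell^2),
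\]
because $\ell=\rho_{k-1}^{\nu\mu+O(\delta)}$ and $2\mu-1/\nu<\nu\mu$.
Thus $V^\flat+|XV^\flat|=o(\lambda^2)$, and \eqref{eqn:vf} follows.
\end{proof}

\section{Propagation estimates}\label{sec:prop}

Here we use only the bounds \eqref{eqn:symbol}. Let $\cH_\lambda$ be the spectral
subspace of $H$ for the interval $[\lambda^2/4,4\lambda^2]$.
It is spanned by finitely many eigenfunctions. These decay exponentially
\cite{Ag}, and so belong to the Schwartz class by elliptic regularity.
A family of vectors or operators is called \emph{negligible} if its norm is
$O(\lambda^{-N})$ for every $N$.

\begin{lemma}\label{lem:moment}
For every $j\ge0$ we have $\|V^{j/2}v\|\le C_j\lambda^j\|v\|$ for $v\in\cH_\lambda$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\operatorname{Re}\langle Hv,V^jv\rangle
=\tfrac12\|\nabla(V^{j/2}v)\|^2-\tfrac12\|(\nabla V^{j/2})v\|^2+\|V^{(j+1)/2}v\|^2.
\]
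Since $|\nabla V|\lesssim V$, it follows that
\[
\|V^{(j+1)/2}v\|^2\le\|V^{j/2}Hv\|\,\|V^{j/2}v\|+C_j\|V^{j/2}v\|^2.
\]
As $Hv\in\cH_\lambda$ and $\|Hv\|\le4\lambda^2\|v\|$, induction on $j$ concludes the proof.
\end{proof}

Let $\varepsilon=\varepsilon(\lambda)>0$ satisfy $\lambda\varepsilon\le\lambda^{-c}$
for some fixed $c>0$. We write $\ad_AT=[A,T]$.

\begin{definition}
Let $A$ be a $\lambda$-dependent self-adjoint operator which is either
multiplication by a real $C_0^\infty$ function, or of the form
$Z\cdot D+D\cdot Z$ with a real $C_0^\infty$ vector field $Z$.
We call $A$ admissible if
\begin{equation}\label{eqn:adm}
|\langle(\ad_A^jH)v,v\rangle|\le C_j\varepsilon^j\langle(H+\lambda^2)v,v\rangle
\quad(j\ge1,\ v\in C_0^\infty).
\end{equation}
A $\lambda$-dependent bounded operator $T$ is called regular if
$e^{i\tau A}Te^{-i\tau A}$ is smooth in $\tau$ and
$\|\ad_A^jT\|\le C_j\varepsilon^j$ for all $j\ge0$.
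\end{definition}

\begin{lemma}\label{lem:reg}
Let $A$ be admissible and let $T$ be regular.
\begin{enumerate}
\item[\textup{(1)}] For $f\in C_0^\infty(\R)$ the operator $f(H/\lambda^2)$ is regular.
\item[\textup{(2)}] If $\varphi'\in C_0^\infty(\R)$, then, uniformly under translations of $\varphi$,
\[
\|[T,\varphi(A)]\|\lesssim\varepsilon,\qquad
\|[T,\varphi(A)]-\varphi'(A)[T,A]\|\lesssim\varepsilon^2.
\]
\item[\textup{(3)}] If $I$ and $I'$ are intervals, possibly unbounded, at distance at least
a fixed $\eta>0$, then $\one_I(A)T\one_{I'}(A)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $e^{i\tau A}$ preserves the form domain of $H$.
The operator $e^{i\tau A}He^{-i\tau A}-H$ is differential of order at most two,
with compactly supported coefficients that are smooth in $\tau$.
So we may differentiate the conjugated resolvent of $H/\lambda^2$ in $\tau$.
By \eqref{eqn:adm} this gives, for bounded nonreal $z$,
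\[
\|\ad_A^j(H/\lambda^2-z)^{-1}\|\lesssim\varepsilon^j|\operatorname{Im}z|^{-j-1}.
\]
We insert this in the Helffer-Sj\"ostrand formula \cite[Chapter 8]{DS}
\[
f(H/\lambda^2)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde f(z)\,
(H/\lambda^2-z)^{-1}\,d\operatorname{Re}z\,d\operatorname{Im}z,
\]
where $\tilde f\in C_0^\infty(\mathbb C)$ extends $f$ and
$\bar\partial\tilde f=O(|\operatorname{Im}z|^N)$ for all $N$.

(2) With $\varphi'(\cdot)=\int\Phi(\tau)e^{i\tau\,\cdot}\,d\tau$, we have
\[
[T,\varphi(A)]=\int_\R\Phi(\tau)\int_0^1e^{i\alpha\tau A}[T,A]e^{i(1-\alpha)\tau A}
\,d\alpha\,d\tau.
\]
This gives the first bound. Moving the last exponential to the left gives the second.

(3) Choose $\varphi$ as in (2), equal to $1$ on $I$ and to $0$ on $I'$. Then
\[
\one_I(A)T\one_{I'}(A)=\one_I(A)(\ad_{\varphi(A)}^jT)\one_{I'}(A)
\]
for every $j$. Iterating the formula in (2), we see that this is $O(\varepsilon^j)$.
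\end{proof}

The following is a version of the minimal velocity estimate of \cite{HSS} with a
large parameter. It allows the commutator to be negative in a region which
the solution does not visit. Let $f\in C_0^\infty((1/2,2))$, and let
\[
u(t)=e^{-itH}f(H/\lambda^2)v_0\qquad(0\le t\le t_1),
\]
where $v_0$ may depend on $\lambda$ and $\|v_0\|\le1$. All estimates are uniform in $t$.

\begin{proposition}\label{prop:vel}
Let $A$ be admissible, let $\vartheta$ be a regular multiplication operator, and
let $\gamma,a_0\in\R$ be fixed. Assume that
\begin{equation}\label{eqn:mourre}
\langle i[H,A]v,v\rangle\ge\gamma\|v\|^2-C\lambda^2\varepsilon\|\vartheta v\|\,\|v\|
\quad(v\in\cH_\lambda),
\end{equation}
and that $\vartheta u(t)$ and $\one_{(-\infty,a_0]}(A)u(0)$ are negligible. Then
\[
\one_{(-\infty,a_0+\gamma t-\eta]}(A)u(t)
\]
is negligible for every $\eta>0$.
\end{proposition}

\begin{proof}
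Choose $f_0\in C_0^\infty(\R;\R)$ with $f_0(\tau)=\tau$ on $[1/4,4]$, and put
\[
\widetilde H=\lambda^2f_0(H/\lambda^2),\qquad M=i[\widetilde H,A].
\]
Then $u(t)=e^{-it\widetilde H}u(0)$, and $M$ and $i[H,A]$ define the same form on
$\cH_\lambda$. Both $\lambda^{-2}\widetilde H$ and $(\lambda^2\varepsilon)^{-1}M$ are regular.
Let $\Pi=f_1(H/\lambda^2)$, where $f_1\in C_0^\infty((1/4,4);[0,1])$ equals $1$ on
$[1/2,2]$. Thus $\Pi u=u$.

Given $\eta>0$, choose a real $\psi\in C_0^\infty((a_0-\eta,a_0-\eta/2))$ with
$\int\psi^2=1$, and let $\varphi(\tau)=\int_\tau^\infty\psi^2$.
Let $\tilde\psi$ be the characteristic function of $[a_0-2\eta,a_0-\eta/4]$.
These three functions will be evaluated at $A-\gamma t$. We claim that
\begin{equation}\label{eqn:di}
\frac d{dt}\langle\varphi u,u\rangle\le C\lambda^2\varepsilon^2\|\tilde\psi u\|^2
+O(\lambda^{-\infty}).
\end{equation}

Put $R=i[\widetilde H,\varphi]+\psi M\psi$. Then
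\[
\frac d{dt}\langle\varphi u,u\rangle
=\gamma\|\psi u\|^2-\langle M\psi u,\psi u\rangle+\langle Ru,u\rangle.
\]
By Lemma \ref{lem:reg} (2), $\|R\|\lesssim\lambda^2\varepsilon^2$.
The function $\varphi$ is constant on a fixed neighborhood of each of the two
half-lines where $\tilde\psi=0$. Hence Lemma \ref{lem:reg} (3) shows that
$R-\tilde\psi R\tilde\psi$ is negligible, and $\langle Ru,u\rangle$ is bounded by
the right hand side of \eqref{eqn:di}.

For any regular $T$, the same lemma gives
\[
\|[T,\psi]u\|\lesssim\varepsilon\|\tilde\psi u\|+O(\lambda^{-\infty}).
\]
We apply this with $T=\Pi$ and $T=\vartheta$. For $v=\Pi\psi u\in\cH_\lambda$ we obtain
\[
\|v-\psi u\|+\|\vartheta v\|\lesssim\varepsilon\|\tilde\psi u\|+O(\lambda^{-\infty}).
\]
Since $\|M\|\lesssim\lambda^2\varepsilon$, the assumption \eqref{eqn:mourre} yields
\[
\langle M\psi u,\psi u\rangle\ge\gamma\|\psi u\|^2
-C(\lambda^2\varepsilon^2+\varepsilon)\|\tilde\psi u\|^2-O(\lambda^{-\infty}).
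\]
We may assume $\varepsilon\ge\lambda^{-2}$, since increasing $\varepsilon$ preserves the
hypotheses (take $c\le1$). This proves \eqref{eqn:di}.

Now $\langle\varphi u,u\rangle$ is negligible at $t=0$, and
$\lambda^2\varepsilon^2\le\lambda^{-2c}$. If the vector in the conclusion is
$O(\lambda^{-cj})$ for every $\eta>0$, then so is $\tilde\psi u$.
Integrating \eqref{eqn:di}, we find that the vector is $O(\lambda^{-c(j+1)})$ for
every $\eta>0$. Induction from $j=0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:thm}

Part (1) was proved in Section \ref{sec:pot}. For part (2) we keep the notation
of Section \ref{sec:vf} and set
\[
\varepsilon=\frac1{\lambda\Lambda},\qquad B_\lambda=B(\rho_{k-1}/16).
\]
Fix $0<t_0<t_1$ and $f\in C_0^\infty((1/2,2))$. Our goal is to show that
\begin{equation}\label{eqn:goal}
\sup_{t_0\le t\le t_1}\|\one_{B_\lambda}e^{-itH}f(H/\lambda^2)\one_{B_\lambda}\|
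=O(\lambda^{-\infty}).
\end{equation}
Let $u(t)=e^{-itH}f(H/\lambda^2)v_0$, where $v_0$ is any unit vector supported
in $B_\lambda$. The function
\[
\vartheta_1=\chi\bigl(2V/(\lambda^2\Lambda')\bigr)
\]
equals $1$ where $V\ge\lambda^2\Lambda'$. By Lemma \ref{lem:moment},
$\vartheta_1u(t)$ is negligible.

The first lemma says that the solution has no time to leave the tube.

\begin{lemma}\label{lem:delay}
The vector $\one_{\{\kappa\le1/2\}}u(t)$ is negligible for $0\le t\le t_1$.
\end{lemma}

\begin{proof}
Take $A=\kappa$. Then
\[
i[H,A]=\tfrac12(\nabla\kappa\cdot D+D\cdot\nabla\kappa),\qquad
\ad_A^2H=-|\nabla\kappa|^2,
\]
and the higher commutators vanish. Since $|\nabla\kappa|\lesssim\rho^{-1}\le\lambda\varepsilon$,
the operator $A$ is admissible. It commutes with $\vartheta_1$.
By Lemma \ref{lem:wall} (2),
\[
|\nabla\kappa|\lesssim(\lambda\Lambda')^{-1}+\rho^{-1}\vartheta_1.
\]
For $v\in\cH_\lambda$ we have $\|\nabla v\|\lesssim\lambda\|v\|$, and therefore
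\[
|\langle i[H,A]v,v\rangle|\lesssim\frac{\|v\|^2}{\Lambda'}
+\lambda^2\varepsilon\|\vartheta_1v\|\,\|v\|.
\]
So \eqref{eqn:mourre} holds with $\gamma=-1/(4t_1)$ for large $\lambda$.
As $\kappa=1$ on $B_\lambda$, Lemma \ref{lem:reg} shows that
$\one_{\{\kappa\le7/8\}}u(0)$ is negligible.
We conclude by Proposition \ref{prop:vel} with $a_0=7/8$ and $\eta=1/8$.
\end{proof}

From now on we take the vector field $X$ of Proposition \ref{prop:vf} and put
\[
A=\frac1{2\lambda^2}(X\cdot D+D\cdot X),\qquad
\vartheta=1-\chi(4\kappa)(1-\vartheta_1).
\]
Then $\vartheta=1$ outside $\Omega$, and $|\nabla\vartheta|\lesssim1$.
By Lemma \ref{lem:delay}, $\vartheta u(t)$ is negligible.

\begin{lemma}\label{lem:positive}
The operator $A$ is admissible, $\vartheta$ is regular, and \eqref{eqn:mourre}
holds with $\gamma=\delta/8$ for large $\lambda$.
\end{lemma}

\begin{proof}
Write $\beta=\lambda^2\varepsilon=\lambda/\Lambda$. Since $\delta$ is small,
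Proposition \ref{prop:vf} (1) gives
\begin{equation}\label{eqn:Xb}
|\partial^\alpha X|\lesssim\beta\rho^{1/3-|\alpha|}.
\end{equation}
By induction on $j$, the $j$-fold commutator of $\lambda^2A$ with $\sum D_l^2$ is a
differential operator of order at most two whose coefficients have
$\alpha$th derivatives $O(\beta^j\rho^{-|\alpha|})$.
Its quadratic form is thus $O(\beta^j\|v\|_{H^1}^2)$.

Next we claim that $|X^jV|\lesssim\beta^jV$. Outside $B(\rho/4)$ this follows from
\eqref{eqn:Xb} and \eqref{eqn:symbol}. Inside $B(\rho/4)$ it follows from
\eqref{eqn:symbol}, because there $X=X_k$ and all its derivatives are $O(\ell)$,
and $\ell\le\beta$. Hence $A$ is admissible. We also have
$|X^j\kappa|\lesssim\beta^j$, so $|X^j\vartheta|\lesssim\beta^j$ and $\vartheta$ is regular.

For $v\in\cH_\lambda$ the commutator is given by
\[
\lambda^2\langle i[H,A]v,v\rangle
=\int\Bigl\{\operatorname{Re}\bigl((\nabla v\cdot\nabla)X\cdot\nabla\bar v\bigr)
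-\bigl(XV+\tfrac14\Delta\operatorname{div}X\bigr)|v|^2\Bigr\}\,dx.
\]
Let $\mathcal E=\frac12|\nabla v|^2+V|v|^2$. By \eqref{eqn:vf} and \eqref{eqn:Xb}, the
integrand is at least $\delta\mathcal E-o(\lambda^2)|v|^2$ on $\Omega$.
It is at least $-C\beta\mathcal E$ everywhere. Moreover
$\int\mathcal E\,dx\ge\lambda^2\|v\|^2/4$, and
\[
\int\vartheta^2\mathcal E\,dx
=\operatorname{Re}\langle Hv,\vartheta^2v\rangle
-\operatorname{Re}\int\vartheta\bar v\,\nabla\vartheta\cdot\nabla v\,dx
\lesssim\lambda^2\|\vartheta v\|\,\|v\|.
\]
Combining these estimates, we get
\[
\langle i[H,A]v,v\rangle\ge\Bigl(\frac\delta4-o(1)\Bigr)\|v\|^2
-C\beta\|\vartheta v\|\,\|v\|.\qedhere
\]
\end{proof}

The last lemma shows that $A$ is small on states near the origin.

\begin{lemma}\label{lem:source}
For $f_1\in C_0^\infty((1/4,4))$ and $\eta>0$, the operator
\[
\one_{\{|A|\ge\eta\}}f_1(H/\lambda^2)\one_{B_\lambda}
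\]
is negligible.
\end{lemma}

\begin{proof}
For $l=1,2$ let $\phi_l$ be a cutoff which equals $1$ on $lB_\lambda$, is supported
in $(l+1)B_\lambda$, and has derivatives $O(\rho_{k-1}^{-|\alpha|})$.
Multiplication by $\phi_1$ is admissible, as in the proof of Lemma \ref{lem:delay}.
Lemma \ref{lem:reg}, applied with this operator in place of $A$, shows that
$(1-\phi_2)f_1(H/\lambda^2)\one_{B_\lambda}$ is negligible.

On $4B_\lambda\subset Z_{k-1}$ we have $V=V^\flat$. Hence
$|\partial^\alpha V|\lesssim\lambda^2$ there, by Lemma \ref{lem:wall} (1) and
\eqref{eqn:symbol}. Interior elliptic estimates give
$\|\phi_2v\|_{H^j}\lesssim\lambda^j\|v\|$ for $v\in\cH_\lambda$.
On the same ball, $X$ and its derivatives are $O(\ell)$. Therefore
\[
\|A^j\phi_2f_1(H/\lambda^2)\|\lesssim(\ell/\lambda)^j\le\Lambda^{-j}
\]
for every $j$, and the lemma follows.
\end{proof}

\noindent{\it Proof of Theorem \textup{\ref{thm:main} (2)}.}\enskip
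Let $\gamma=\delta/8$ and $\eta=\gamma t_0/3$.
By Lemma \ref{lem:source}, $\one_{\{A\le-\eta\}}u(0)$ is negligible.
Lemma \ref{lem:positive} allows us to apply Proposition \ref{prop:vel} with
$a_0=-\eta$. We conclude that $\one_{\{A\le\eta\}}u(t)$ is negligible for
$t_0\le t\le t_1$. Take a real $f_1$ as in Lemma \ref{lem:source} with
$f_1f=f$, and write
\[
\one_{B_\lambda}u(t)=\one_{B_\lambda}f_1(H/\lambda^2)\one_{\{A>\eta\}}u(t)
+\one_{B_\lambda}f_1(H/\lambda^2)\one_{\{A\le\eta\}}u(t).
\]
We have just treated the second term. The first is negligible by the adjoint of
Lemma \ref{lem:source}. This proves \eqref{eqn:goal}.

The radius of $B_\lambda$ is at least $\lambda^{c_1}$ for some fixed $c_1>0$ and all
large $\lambda$. Hence \eqref{eqn:goal} implies
\[
\sup_{t_0\le t\le t_1}
\|\langle x\rangle^{-N}e^{-itH}f(H/\lambda^2)\langle x\rangle^{-N}\|
\lesssim\lambda^{-c_1N}
\]
for every $N>0$ and every $f\in C_0^\infty((1/2,2))$. Choose $f$ such that
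$\sum_{l\in\mathbb Z}f(2^{-l}\tau)=1$ for $\tau>0$. We apply the last estimate to
$\tau^jf(\tau)$ with $\lambda^2=2^l$ and sum over large $l$. The sum converges if
$c_1N>2j$, and the remaining values of $l$ contribute a bounded operator.
This proves \eqref{eqn:main} for positive times. Negative times follow by taking adjoints.
\qed

\section{Proof of Corollaries \ref{cor:fs} and \ref{cor:decay}}\label{sec:cor}

\noindent{\it Proof of Corollary \textup{\ref{cor:fs}}.}\enskip
Let $H_x$ and $H_y$ denote the differential operator $H$ acting in $x$ and in $y$.
The distribution $(H_x+H_y)^jE(t,\cdot,\cdot)$ is the kernel of $2^jH^je^{-itH}$.
By \eqref{eqn:main} it belongs to $H^{-n-1}_{\rm loc}(\R^{2n})$ for every $j$,
locally uniformly in $t\ne0$. Since $H_x+H_y$ is elliptic on $\R^{2n}$, all
derivatives of $E$ in $(x,y)$ are locally bounded for $t\ne0$.
The equation $\partial_tE=-iH_xE$ then gives smoothness in all variables.

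For the second assertion we use Whitney's approximation theorem
\cite[Lemma 6]{Wh}. Given a real $U\in C^\infty(\R^n)$ and numbers $\epsilon_l>0$,
it provides a real analytic $\widetilde U$ such that
$|\partial^\alpha(\widetilde U-U)(x)|<\epsilon_l$ whenever $|\alpha|\le l\le|x|$,
$l=0,1,2,\dots$. We take $\epsilon_l=e^{-l}$, so that $\widetilde U-U$ is a Schwartz
function bounded by $1$. Then
\[
W=2\langle x\rangle^{m_n}+\widetilde U-U
\]
satisfies (A) with $m=m_n$, and $V=W+U=2\langle x\rangle^{m_n}+\widetilde U$ is real analytic.
\qed

\medskip

\noindent{\it Proof of Corollary \textup{\ref{cor:decay}}.}\enskip
By \eqref{eqn:main}, $H^ju(t)\in L^2_{\rm loc}(\R^n)$ for every $j$, locally
uniformly in $t\ne0$. Elliptic regularity gives smoothness in $x$, and
\eqref{eqn:ivp} gives smoothness in $(t,x)$.
\qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon,
{\it Lectures on exponential decay of solutions of second-order elliptic equations},
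Mathematical Notes 29, Princeton University Press, 1982.

\bibitem{CKS} W. Craig, T. Kappeler and W. Strauss,
Microlocal dispersive smoothing for the Schr\"odinger equation,
Comm. Pure Appl. Math. {\bf 48} (1995), 769--860.

\bibitem{DS} M. Dimassi and J. Sj\"ostrand,
{\it Spectral asymptotics in the semi-classical limit},
Cambridge University Press, 1999.

\bibitem{Do} S. Doi,
Smoothing effects of Schr\"odinger evolution groups on Riemannian manifolds,
Duke Math. J. {\bf 82} (1996), 679--706.

\bibitem{Fu} D. Fujiwara,
A construction of the fundamental solution for the Schr\"odinger equation,
J. Analyse Math. {\bf 35} (1979), 41--96.

\bibitem{HSS} W. Hunziker, I. M. Sigal and A. Soffer,
Minimal escape velocities,
Comm. Partial Differential Equations {\bf 24} (1999), 2279--2295.

\bibitem{KRY} L. Kapitanski, I. Rodnianski and K. Yajima,
On the fundamental solution of a perturbed harmonic oscillator,
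Topol. Methods Nonlinear Anal. {\bf 9} (1997), 77--106.

\bibitem{KNT} K. Kato, W. Nakahashi and Y. Tadano,
Non-smoothness of the fundamental solutions for Schr\"odinger equations with
super-quadratic and spherically symmetric potential, arXiv preprint.

\bibitem{MNS} A. Martinez, S. Nakamura and V. Sordoni,
Analytic smoothing effect for the Schr\"odinger equation with long-range perturbation,
Comm. Pure Appl. Math. {\bf 59} (2006), 1330--1351.

\bibitem{Mi} R. Mizuhara,
Microlocal smoothing effect for the Schr\"odinger evolution equation in a Gevrey class,
arXiv:0804.2547.

\bibitem{MRS} C. S. Morawetz, J. V. Ralston and W. A. Strauss,
Decay of solutions of the wave equation outside nontrapping obstacles,
Comm. Pure Appl. Math. {\bf 30} (1977), 447--508.

\bibitem{Mo} E. Mourre,
Absence of singular continuous spectrum for certain self-adjoint operators,
Comm. Math. Phys. {\bf 78} (1981), 391--408.

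\bibitem{Na} S. Nakamura,
Propagation of the homogeneous wave front set for Schr\"odinger equations,
Duke Math. J. {\bf 126} (2005), 349--367.

\bibitem{Ta} K. Taira,
Smoothness of the fundamental solution of Schr\"odinger equations with mild trapping,
arXiv:2203.01499.

\bibitem{Wh} H. Whitney,
Analytic extensions of differentiable functions defined in closed sets,
Trans. Amer. Math. Soc. {\bf 36} (1934), 63--89.

\bibitem{Ya} K. Yajima,
Smoothness and non-smoothness of the fundamental solution of time dependent
Schr\"odinger equations,
Comm. Math. Phys. {\bf 181} (1996), 605--629.

\bibitem{Ze} S. Zelditch,
Reconstruction of singularities for solutions of Schr\"odinger's equation,
Comm. Math. Phys. {\bf 90} (1983), 1--26.

\end{thebibliography}

\end{document}
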